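\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}

\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\T}[1]{\mathcal{#1}}
\newcommand{\CCn}{\mathfrak{C}_n}
\newcommand{\Grig}{\mathfrak{G}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathsf{M}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Torsion subgroups and roots in groups of\\ bi-synchronizing transducers}
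\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the first Grigorchuk group embeds in the automorphism group of the one-sided full shift on three letters, and hence in the automorphism group of every non-trivial two-sided mixing shift of finite type. These groups therefore have finitely generated infinite torsion subgroups and subgroups of intermediate growth. We also embed every proper subgroup of $\Q$ in the automorphism group of the two-sided full shift, which answers a question of Boyle, Lind and Rudolph. The proofs combine conjugation by synchronizing transducers with a self-simulation argument.
\end{abstract}

\section{Introduction}

Every automorphism of a Higman--Thompson group $G_{n,r}$ is conjugation by a bi-synchronizing transducer \cite{BCMNO}. The synchronous transducers of this kind give a subgroup $\T{H}_n$ of $\Out(G_{n,r})$, which \cite{BCO} identifies with the automorphism group of the one-sided full shift over $X_n=\{0,\ldots,n-1\}$. This in turn is a subgroup of the automorphism group $\Aut(X_n^{\Z},\sigma)$ of the two-sided full shift, the group of reversible cellular automata. In this paper we settle two problems about the subgroups of these groups.

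The group $\Aut(X_n^{\Z},\sigma)$ is residually finite \cite{BLR}. It contains all finite groups \cite{Hedlund}, free groups \cite{BLR}, right-angled Artin groups and all countable locally finite residually finite groups \cite{KimRoush}, and it has distorted cyclic subgroups \cite{CallardSalo}. We refer to \cite{SaloNote,SaloUniversal} for further constructions and questions.

Our first problem is the general Burnside problem: must a finitely generated torsion group of automorphisms of a full shift be finite? To our knowledge this has been open, as has the existence of a subgroup of intermediate growth. In neighbouring classes the answer is yes. Finitely generated torsion subgroups of $V_n=G_{n,1}$ are finite \cite{Rover}, and the states of a synchronous synchronizing transducer never generate an infinite torsion group or a group of intermediate growth \cite{SilvaSteinberg,Olukoya}. Let $\Grig$ be the first Grigorchuk group, a finitely generated infinite $2$-group \cite{Grig80} of intermediate growth \cite{Grig84}. Our main result is as follows.

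\begin{theorem}\label{thm:grig}
For every $n\ge 3$, the group $\Grig$ embeds in $\T{H}_n$, in $\Aut(V_n)$ and in $\Out(V_n)$.
\end{theorem}

For $\T{H}_n$ the bound on $n$ is sharp, since $\T{H}_2$ has order two \cite{Hedlund}.

Our second problem dates from 1988. Boyle, Lind and Rudolph \cite[Section 3]{BLR} ask whether $\Z[1/q]$ can embed in the automorphism group of a mixing shift of finite type for a prime $q$, that is, whether an automorphism of infinite order can have an infinite chain of $q$th roots. For a prime $p$, let $\Z_{(p)}$ be the additive group of rationals whose denominators are prime to $p$. It contains $\Z[1/q]$ for every prime $q\neq p$.

\begin{theorem}\label{thm:roots}
For every prime $p$ and every $n>p$, the group $\Z_{(p)}$ embeds in $\T{H}_n$, in $\Aut(V_n)$ and in $\Out(V_n)$.
\end{theorem}

\begin{corollary}\label{cor:sft}
Let $Y$ be a two-sided mixing shift of finite type with more than one point. Then $\Aut(Y,\sigma)$ contains a copy of $\Grig$, and a subgroup of $\Q$ embeds in $\Aut(Y,\sigma)$ if and only if it is a proper subgroup.
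\end{corollary}

One step of our construction parallels an idea of Donoven and Olukoya \cite{DO}, which extends work of Bleak, Donoven and Jonu\v{s}as \cite{BDJ}. Let $T$ be a synchronous synchronizing transducer with inverse $S$. The automaton group generated by $TS$ may alter every letter of an infinite word, yet conjugation by $T$ turns it into a finite group which alters only a bounded prefix \cite[Section 3]{DO}. Thus the long range of a finite group can be moved into a conjugator.

The group $\Grig$ is generated by two finite subgroups. We conjugate each of them to a group of range one, so that all long-range behaviour is carried by a single synchronizing transducer, the quotient of the two conjugators. We then write this transducer as a word in maps of range one, and place one letter on every second edge of a Schreier graph of $\Grig$. This produces an action of short range whose sections form the action we began with. Finally, a fixed point argument makes the new action one of the same kind as the old.

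Several other ingredients are borrowed. Computing with commutators is due to Barrington \cite{Barrington} and to Ben-Or and Cleve \cite{BenOrCleve}, and Salo \cite{SaloUniversal} uses it for cellular automata. Our handling of scratch space follows \cite{Bennett,Barenco}. Simulation on marked blocks goes back to \cite{BLR,KimRoush}. Self-simulation through Kleene's recursion theorem is the method of G\'acs \cite{Gacs} and of Durand, Romashchenko and Shen \cite{DRS}; a reversible version appears in \cite{Zinoviadis}. Here the relations of a group must hold on every input, so we need a simulation whose effect is known exactly on malformed inputs as well.

The paper is arranged as follows. Section~\ref{sec:prelim} introduces a group $\T{U}_p$ in which all our constructions take place, and states the conjugation lemma. In Section~\ref{sec:words} we write certain elements of $\T{U}_p$ as short words in a fixed finite set. Section~\ref{sec:self} contains the self-simulation theorem. We prove Theorem~\ref{thm:grig} in Section~\ref{sec:grig}, and Theorem~\ref{thm:roots} and Corollary~\ref{cor:sft} in Section~\ref{sec:roots}. Section~\ref{sec:open} lists some open problems.

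\section{Preliminaries}\label{sec:prelim}

Let $\CCn=X_n^{\omega}$, with positions numbered from $0$. Permutations and homeomorphisms act on the right, so $gh$ means $g$ followed by $h$. Homomorphisms and other functions are written on the left.

A \emph{synchronous transducer} $T=\gen{X_n,Q,\pi,\lambda}$ has a finite set of states $Q$, a transition function $\pi:X_n\times Q\to Q$ and an output function $\lambda:X_n\times Q\to X_n$. Once an initial state is chosen, it rewrites elements of $\CCn$ letter by letter. It is \emph{synchronizing} if, for some $r$, the state reached after reading a word of length $r$ depends only on that word. The group $V_n$ consists of the homeomorphisms of $\CCn$ that are locally of the form $\alpha\chi\mapsto\beta\chi$ for finite words $\alpha,\beta$.

\begin{proposition}[{\cite[Proposition 2.3]{DO}, after \cite{BCMNO}}]\label{prop:DO}
If a homeomorphism $g$ of $\CCn$ is induced by a synchronizing transducer, then $g^{-1}V_ng\le V_n$.
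\end{proposition}

We say that a map $g:\CCn\to\CCn$ is \emph{local of range $r$} if
\[
(\xi g)_i=\Phi(\xi_{i-r},\ldots,\xi_i)\qquad(i\ge0)
\]
for a rule $\Phi$ with $\Phi(0,\ldots,0)=0$. Here and below, entries at negative positions are taken to be $0$. A composition of local maps is local, and its rule is the composition of their rules. Let $\T{A}_n$ be the group of bijections $g$ of $\CCn$ such that $g$ and $g^{-1}$ are both local.

\begin{lemma}\label{lem:An}
The group $\T{A}_n$ embeds in $\T{H}_n$, $\Aut(X_n^\Z,\sigma)$, $\Aut(V_n)$ and $\Out(V_n)$.
\end{lemma}
\begin{proof}
A local map determines its rule, up to unused variables. Applying the rule to left-infinite and to bi-infinite sequences gives the first two embeddings.

A local map of range $r$ is induced by the transducer which remembers the last $r$ letters, and this transducer is synchronizing. By Proposition~\ref{prop:DO}, applied to $g$ and $g^{-1}$, each $g\in\T{A}_n$ normalises $V_n$. A homeomorphism which centralises $V_n$ preserves the support of every element of $V_n$, and so is trivial. Hence, if $g$ induces an inner automorphism, then $g\in V_n$. In that case $(\alpha\chi)g=\beta\chi$ for some $\alpha,\beta$ and all $\chi$. Since $g$ is an automorphism of the rooted tree, $|\alpha|=|\beta|$. Letting $\chi$ vary shows that the rule of $g$ is that of the identity.
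\end{proof}

For the rest of the paper $p$ is a prime, $\F=\Z/p\Z$ and $B=\F^7$.

\begin{definition}
Let $\T{U}_p$ be the group of bijections $g$ of $B^\omega$ such that $g$ and $g^{-1}$ both have the form
\[
(\xi g)_i=\xi_i+\Phi(\xi_{i-r},\ldots,\xi_{i-1}),\qquad \Phi(0,\ldots,0)=0 .
\]
\end{definition}

The amount added to a letter depends only on earlier letters. Therefore $\T{U}_p$ also acts on finite words over $B$, and on finite words whose last letter has some coordinates missing.

\begin{lemma}\label{lem:Up}
If $n>p$, then $\T{U}_p$ embeds in $\T{A}_n$.
\end{lemma}
\begin{proof}
Call the letters $0,\ldots,p-1$ of $X_n$ digits. A \emph{cell} of $\chi\in\CCn$ is an occurrence of the letter $p$, together with the longest run of at most seven digits that follows it. A \emph{train} is a maximal sequence of adjacent cells in which every cell, except possibly the last, has seven digits. The digits of a train spell a word over $B$, whose last letter may be incomplete. Let $g\in\T{U}_p$ act on each such word and fix all other letters of $\chi$.

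Changing digits does not change the trains, so this is an action. The change at a position is determined by the letter there and by boundedly many letters to its left, so the action is by local maps. It is faithful because $\chi$ may be a single infinite train.
\end{proof}

By Lemmas~\ref{lem:An} and~\ref{lem:Up}, it suffices to embed $\Grig$ in $\T{U}_2$ and $\Z_{(p)}$ in $\T{U}_p$. The next lemma isolates one step of the conjugation used in \cite{BDJ,DO}.

\begin{lemma}\label{lem:conj}
Let a group $H$ act on sets $\Omega$ and $Y$, and let $\kappa\mapsto h_\kappa$ be a map $\Omega\to H$ with $h_{\kappa s}=h_\kappa s$ for all $s\in H$. Define a permutation $U$ of $\Omega\times Y$ by $(\kappa,y)U=(\kappa,yh_\kappa)$. If $\hat s$ denotes the diagonal action of $s\in H$, then
\[
(\kappa,y)\,U\hat sU^{-1}=(\kappa s,y).
\]
\end{lemma}
\begin{proof}
The three factors send $(\kappa,y)$ in turn to $(\kappa,yh_\kappa)$, to $(\kappa s,yh_{\kappa s})$ and to $(\kappa s,y)$.
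\end{proof}

\begin{example}
Let $H$ have order two, and let it exchange $0$ and $1$ in $\Omega=X_2$ and at every position of $Y=\mathfrak{C}_2$. Then $U$ conjugates the map which flips every letter of an infinite word to the map which flips only the first. The synchronizing transducer of \cite[Examples 4.3 and 5.2]{DO} has the same effect.
\end{example}

\section{Short words for transducers of long range}\label{sec:words}

In this section we show that a transducer of very long range can be a fairly short word in transducers of range one, and that the letters of this word are easy to compute.

An element of $B^\omega$ consists of seven elements of $\F^\omega$, which we call \emph{tracks} and denote by
\[
z,\quad f_1,\ f_2,\quad x,\quad y_1,\ y_2,\ y_3 .
\]
The last three are the \emph{registers}. The \emph{delay} $\delta:\F^\omega\to\F^\omega$ inserts a $0$ at the front of a sequence. It respects pointwise sums and products. A \emph{signal} is a function $B^\omega\to\F^\omega$ built from tracks by sums, differences, products and delays. A signal is \emph{plain} if it does not involve the registers. For a track $u$ and a signal $\varphi$, we write $[u;\varphi]$ for the map of $B^\omega$ which adds $\varphi(\xi)$ to the track $u$ of $\xi$.

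\begin{definition}
A \emph{gate} is a map $[u;\epsilon\,\delta v]$ or $[u;\epsilon\,\delta(vv')]$, where $\epsilon\in\F$ and $v,v'$ are tracks other than $u$. We denote the finite set of gates by $\Sigma$.
\end{definition}

The set $\Sigma$ lies in $\T{U}_p$, contains the identity and is closed under inversion. Every gate $\gamma$ satisfies $\gamma^p=1$. The \emph{value} of a word $W$ over $\Sigma$ is the product of its letters. We denote these letters by $W(0),W(1),\ldots$, and put $W(j)=1$ for $j\ge|W|$.

\begin{lemma}\label{lem:comm}
Let $u\ne v$ be tracks, let $j\ge1$, let $\varphi$ be a signal, and let $\psi$ be a signal or the constant $1$. Put $P=[u;\delta^j(\psi v)]$ and $Q=[v;\varphi]$. If neither $P$ nor $Q$ changes the value of $\varphi$ or of $\psi$, then
\[
QPQ^{-1}P^{-1}=[u;\delta^j(\psi\varphi)].
\]
\end{lemma}
\begin{proof}
The hypothesis implies that $P^p=Q^p=1$, and that the inverses subtract what $P$ and $Q$ add. The product therefore restores $v$, and it adds $\delta^j(\psi(v+\varphi))-\delta^j(\psi v)$ to $u$.
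\end{proof}

A \emph{circuit} of size $s$ for a plain signal $\varphi$ is a list $\varphi_1,\ldots,\varphi_s=\varphi$. Each term is one of $z,f_1,f_2,x$, or the sum, difference or product of two earlier terms, or $\delta^j$ applied to an earlier term. The numbers $j$ are the \emph{delays} of the circuit, and they are written in binary.

A \emph{straight-line program} for a word over $\Sigma$ is a list of lines, the last of which defines that word. Each line defines a gate, the formal inverse of an earlier word, or the concatenation of two earlier words. Given the program and $j$, the $j$th letter can be found in polynomial time: compute the length of the word on each line, and then descend from the last line.

\begin{proposition}\label{prop:words}
Let $s<D\le J$. Let $\mu$ and $\varphi$ be plain signals, given by circuits of size at most $s$ with delays at most $J$. Suppose that
\begin{enumerate}[label=(\roman*)]
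\item $\mu$ depends only on $z$ and has entries in $\{0,1\}$, and $\mu\varphi=\varphi$;
\item $\varphi$ is unchanged when $x$ is altered at positions where $\delta^D\mu$ equals $1$.
\end{enumerate}
Then $[x;\delta^D\varphi]$ is the value of a word of length at most $2^{O(s)}J^2$. A straight-line program for this word can be computed in time polynomial in $s+\log J$.
\end{proposition}
\begin{proof}
Let $y,y',y''$ denote the registers in any order. By Lemma~\ref{lem:comm}, the map $[y;\delta^{i+j}y']$ is a commutator of $[y'';\delta^iy']$ and $[y;\delta^jy'']$. By repeated halving, $[y;\delta^jy']$ is the value of a word of length at most $4^{\lceil\log_2j\rceil}\le4j^2$ for every $j\ge1$. At most two exponents occur at each stage of the halving, so this word has a program with $O(1+\log j)$ lines.

Say that a plain signal $\alpha$ \emph{has cost} $C$ if we have words of length at most $C$ for the three maps $[y;\alpha]$. Suppose that $\alpha$ and $\beta$ have cost $C$. Then the following hold.
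\begin{enumerate}[label=(\arabic*)]
\item The signals $\alpha\pm\beta$ have cost $2C$.
\item The signal $\delta^j\alpha$ has cost $2C+8j^2$. For $j\geq 1$, apply Lemma~\ref{lem:comm} to $[y;\delta^jy']$ and $[y';\alpha]$.
\item The signal $\delta(\alpha\beta)$ has cost $6C+4$. Apply Lemma~\ref{lem:comm} to the gate $[y;\delta(y''y')]$ and $[y';\alpha]$ to obtain $[y;\delta(\alpha y'')]$, and then to this map and $[y'';\beta]$.
\end{enumerate}

Let $\varphi_1,\varphi_2,\ldots$ be either of the given circuits. We obtain $\delta^i\varphi_i$ by induction on $i$. If $\varphi_i$ is a track, then $\delta\varphi_i$ has cost $1$ and we use (2). Otherwise we first use (2) to obtain $\delta^{i-1}\varphi_k$ for the earlier terms $\varphi_k$ from which $\varphi_i$ is formed. We then use (3) for a product, (1) and (2) for a sum or difference, and (2) for a delay. Every exponent used in (2) is at most $2J$, so $\delta^i\varphi_i$ has cost $2^{O(i)}J^2$. Since $s\le D-1$, one more use of (2) shows that $\delta^{D-1}\mu$ and $\delta^{D-1}\varphi$ have cost $2^{O(s)}J^2$.

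As $\mu$ depends only on $z$, Lemma~\ref{lem:comm} applies to the gate $[x;\delta(y_1y_2)]$ and $[y_2;\delta^{D-1}\mu]$. It gives a word for
\[
P=[x;\delta((\delta^{D-1}\mu)\,y_1)].
\]
The map $P$ alters $x$ only where $\delta^D\mu$ equals $1$, so by (ii) it does not change $\varphi$. We may therefore apply Lemma~\ref{lem:comm} to $P$ and $[y_1;\delta^{D-1}\varphi]$. The result is $[x;\delta^D(\mu\varphi)]=[x;\delta^D\varphi]$.

The construction has $O(s)$ steps, and each adds $O(\log J)$ lines to the program.
\end{proof}

\section{Wreath products in \texorpdfstring{$\T{U}_p$}{Up} and words which simulate each other}\label{sec:self}

\subsection{Blocks and chains}

Fix $m\ge1$. A \emph{label} is a pair $(\kappa,t)$, consisting of a \emph{frame} $\kappa\in\F^2$ and a \emph{clock} $t=t_1\cdots t_m\in\F^m$. Let $\Pi_m$ be the group of permutations of the labels which add a constant to $\kappa$, and add to each $t_j$ a function of $\kappa,t_1,\ldots,t_{j-1}$. Let $\T{W}_m$ be the permutational wreath product $\T{U}_p\wr\Pi_m$. Its elements are the maps
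\[
(\kappa,t,\xi)\mapsto((\kappa,t)\varpi,\ \xi g_{\kappa,t})\qquad(\varpi\in\Pi_m,\ g_{\kappa,t}\in\T{U}_p)
\]
of $\F^2\times\F^m\times B^\omega$. They also act when $\xi$ is a finite word.

\begin{definition}
A \emph{layout} is a triple $(m,k,D)$ of positive integers. Put $\ell=(m+k+10)D$, and consider an element of $B^\omega$.
\begin{enumerate}[label=(\arabic*)]
\item A position $i$ is a \emph{head} if $z_i\ne0$ and $z_{i-1}=\cdots=z_{i-\ell+1}=0$. Its \emph{block} is the interval $[i,i+\ell)$. Distinct blocks are disjoint.
\item The \emph{frame} of the block is the entry of $(f_1,f_2)$ at position $i+1$.
\item For $1\le j\le m+k+8$, \emph{slot} $j$ of the block is the entry of $x$ at position $i+(j+1)D$. The first $m$ slots form the \emph{clock}, the next $k$ the \emph{scratch}, the next one the \emph{flag}, and the last seven the \emph{data}. Thus a block has a label, and its data is a letter of $B$.
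\item The block is \emph{linked} if $i-\ell$ is also a head, the two blocks have the same label, and both have zero scratch.
\item A \emph{chain} is a maximal sequence of adjacent blocks in which all blocks but the first are linked.
\end{enumerate}
\end{definition}

Every block lies in exactly one chain. A chain has a label, and its data form a finite or infinite word over $B$. For $E\in\T{W}_m$, let $\Lambda(E)$ be the map of $B^\omega$ which applies $E$ to the label and data of every chain and changes nothing else.

\begin{proposition}\label{prop:wreath}
For every layout, $\Lambda$ is an injective homomorphism $\T{W}_m\to\T{U}_p$.
\end{proposition}
\begin{proof}
The map $\Lambda(E)$ fixes $z$ and the scratch, and it applies the same permutation to the label of every block. It therefore preserves the chains, so $\Lambda$ is an action. The action is faithful because there are infinite chains with any label and any data.

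Now consider the amounts added by $\Lambda(E)$. A frame receives a constant. A clock digit receives a function of the frame and the earlier digits. Let $r$ bound the ranges of the maps $g_{\kappa,t}$. The data of a block receives a function of its label and of the data of at most $r$ preceding blocks of its chain. Heads are recognised by looking to the left, and whether a block is linked can be read to the left of its data. So every amount added depends on boundedly many strictly earlier letters, and it vanishes if these letters are zero. The same holds for $\Lambda(E^{-1})$, and hence $\Lambda(E)\in\T{U}_p$.
\end{proof}

The \emph{indicator} of a condition is $1$ if the condition holds and $0$ otherwise.

\begin{definition}
Fix a layout and a slot number $j$. A \emph{reading} of a block is one of the following elements of $\F$:
\begin{enumerate}[label=(\alph*)]
\item a digit of its frame, or its slot $i$ for some $i<j$;
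\item the indicator that its slots $1,\ldots,i$ are all equal, for some $i<j$;
\item provided that $j$ is a data slot, the data slot $i\ne j$ of the preceding block if the block is linked, and $0$ otherwise.
\end{enumerate}
A \emph{move} adds a given function of a given list of readings to slot $j$ of every block.
\end{definition}

No reading depends on slot $j$ of any block. So the inverse of a move is the move with the opposite function.

\begin{lemma}\label{lem:move}
Every move has the form $[x;\delta^D\varphi]$, where $\varphi$ and a signal $\mu$ satisfy (i) and (ii) of Proposition~\ref{prop:words}. If the number of readings is bounded, then $\mu$ and $\varphi$ have circuits of size $O(\log\ell)$ with delays at most $2\ell$. These circuits can be computed in time polynomial in $\log\ell$.
\end{lemma}
\begin{proof}
For a signal $\alpha$, the signal $\alpha^{p-1}$ indicates where $\alpha$ is non-zero. For signals with entries in $\{0,1\}$, put $\alpha\vee\beta=\alpha+\beta-\alpha\beta$. The signals $O_r=\bigvee_{0\le i<r}\delta^{id}\alpha$ satisfy
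\[
O_{2r}=O_r\vee\delta^{rd}O_r,\qquad O_{r+1}=\alpha\vee\delta^dO_r .
\]
Hence a disjunction along an arithmetic progression of length $r$ adds only $O(1+\log r)$ terms to a circuit. In particular the indicator of the heads,
\[
h=z^{p-1}-z^{p-1}\bigvee_{i=1}^{\ell-1}\delta^iz^{p-1},
\]
has a circuit of size $O(\log\ell)$.

Put $\mu=\delta^{jD}h$. This signal marks one position in each block, $D$ places before slot $j$. Everything on which a reading depends, apart from the track $z$, lies at the marked position or fewer than $2\ell$ places to its left. At the marked position, a reading of type (a) is a delay of a track. A reading of type (b) is determined by a delayed disjunction of $(x-\delta^Dx)^{p-1}$ along a progression of difference $D$. A reading of type (c) is determined by:
\begin{itemize}
\item the signal $\delta^\ell\mu$, the frames of the two blocks, and one delay of $x$;
\item the disjunction of $(x-\delta^\ell x)^{p-1}$ over the clock;
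\item the disjunctions of $x^{p-1}$ over the scratch of the two blocks.
\end{itemize}

Every function on a finite power of $\F$ is a polynomial. So the amount added by the move is the value, at the marked position, of a polynomial of bounded size in boundedly many of these signals. Let $\varphi$ be $\mu$ times this polynomial. The constant term becomes a multiple of $\mu$, so $\varphi$ is a signal, and it has a circuit of the required size. The move is $[x;\delta^D\varphi]$, and (i) is clear. Condition (ii) holds because $\delta^D\mu$ marks slot $j$, on which no reading depends.
\end{proof}

\subsection{The fixed point}

A \emph{table} is a function $\F^m\to\Sigma$. A \emph{test} is a pair $(\kappa,v)$, where $\kappa\in\F^2$ and $v$ is a word over $\F$ of length at most $m$ whose letters, except possibly the last, are all equal. A label \emph{passes} the test if its frame is $\kappa$ and its clock begins with $v$.

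\begin{definition}
An \emph{instruction} for clock length $m$ is one of the following commands, to be carried out on an element of $\F^2\times\F^m\times B^\omega$ with clock $t$ and last coordinate $\xi$.
\begin{enumerate}[label=(\Roman*)]
\item For a test $(\kappa,v)$ with $|v|<m$: if the label passes, add $1$ to $t_{|v|+1}$.
\item For a test and a gate $\gamma$: if the label passes, apply $\gamma$ to $\xi$.
\item For $\kappa\in\F^2$: if the frame is $\kappa$, apply the table entry at $t$ to $\xi$.
\end{enumerate}
Once a table is supplied, an instruction defines an element of $\T{W}_m$.

A \emph{scheme} consists of two polynomial time algorithms. The first, given $m$ in unary, outputs a list of instructions for clock length $m$. The second computes an \emph{address function} $\nu:\F^*\to\N$, with output in binary. For a word $W$ over $\Sigma$, let $E_m(W)\in\T{W}_m$ be the product of the $m$th list when the table is $t\mapsto W(\nu(t))$.
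\end{definition}

\begin{theorem}\label{thm:self}
For every scheme there is an integer $m_0\geq 2$ with the following property. For all $m\ge m_0$ there are words $W_m$ over $\Sigma$ of length at most $2^{m-2}$, and layouts of clock length $m$ with embeddings $\Lambda_m$, such that the value $w_m$ of $W_m$ satisfies
\[
w_m=\Lambda_m\big(E_m(W_{m+1})\big).
\]
\end{theorem}
\begin{proof}
We use deterministic Turing machines with a single one-way infinite tape. They have one halting state for each gate, which is their output. They halt only with the head on the first square, and a halted configuration does not change.

Let $\M$ be such a machine. Throughout the proof, constants, polynomials and the meaning of `large' may depend on $\M$, on $p$ and on the scheme. Put $R=2^{\lceil\sqrt m\rceil}$. For large $m$ we construct a layout and a word $W(\M,m)$ with three properties.
\begin{enumerate}[label=(\Alph*)]
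\item If $\M$ halts within $R$ steps on every $t\in\F^m$, then the value of $W(\M,m)$ is the image under $\Lambda$ of the product of the $m$th list, taken with the table $t\mapsto\M(t)$.
\item The word $W(\M,m)$ has length at most $2^{m-2}$.
\item A single algorithm, given $\M$, $m$ and $j$, finds letter $j$ of $W(\M,m)$. For fixed $\M$ its running time is polynomial in $m$ and the number of digits of $j$.
\end{enumerate}

\emph{The layout.} Encode the content of a tape square, including the state if the head is there, by $c$ elements of $\F$. We use the layout $(m,\,c(R+1)^2,\,m)$, so that $D=m$ and $\log\ell=O(\sqrt m)$. We regard the scratch as rows $0,\ldots,R$, in this order, each of which holds $R+1$ tape squares.

\emph{Instructions as moves.} Whether a label passes a test is a function of at most five readings of types (a) and (b). So the image under $\Lambda$ of an instruction of type (I) is a single move. A gate fixes the first letter of a word, and it adds to one coordinate of each later letter a function of other coordinates of the preceding letter. Using readings of type (c), we see that the image of an instruction of type (II) is also a single move.

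For type (III), consider the first $R+1$ configurations of $\M$ on input $t\in\F^m$, where $m\le R$, written as rows of $R+1$ squares. Each digit of row $0$ is a function of at most one digit of $t$. Each digit of a later row is a function of at most $3c$ digits of the row before. Only boundedly many different functions occur, and we extend them arbitrarily to inputs which encode nothing. Let $C$ be the product of the moves which add these functions to the scratch slots, one slot at a time in increasing order. Then $C$ reads only the clock and the scratch, and it changes only the scratch. In a block with clock $t$ and zero scratch, it writes the computation of $\M$ on $t$.

Let $\gamma$ be a gate. Let $C_\gamma$ be the move which adds to the flag the indicator that the first square of row $R$ carries the halting state $\gamma$. The map $H=CC_\gamma C^{-1}$ changes only the flag. It adds to the flag a function $\varepsilon$ of the clock and the scratch. Under the hypothesis of (A), if the scratch is zero then $\varepsilon$ is the indicator that $\M(t)=\gamma$.

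Now take the move for the instruction `if the frame is $\kappa$, apply $\gamma$'. It adds an amount $\beta$ to a data slot, and $\beta=0$ in blocks which are not linked. Let $G$ be the move which adds $\beta$ times the flag to that slot. Neither $G$ nor $H$ changes $\varepsilon$ or $\beta$. Hence $HGH^{-1}G^{-1}$ adds $\varepsilon\beta$ to the slot and changes nothing else. Linked blocks have zero scratch, so this product applies $\gamma$ to exactly those chains whose frame is $\kappa$ and whose clock satisfies $\M(t)=\gamma$. The product over all $\gamma\in\Sigma$ is therefore the image of the instruction of type (III).

\emph{The word.} We have replaced the $m$th list by a list of $m^{O(1)}R^2=2^{O(\sqrt m)}$ moves, each with a bounded number of readings. This list is defined whether or not $\M$ halts. It consists of polynomially many single moves and copies of $C^{\pm1}$, and a move of $C^{\pm1}$ is determined by its row, square and digit. So the length of the list, and its $i$th move, can be computed in polynomial time.

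For large $m$, the circuits of Lemma~\ref{lem:move} have size $O(\sqrt m)<D$. By Proposition~\ref{prop:words} with $J=2\ell$, each move is the value of a word of length $2^{O(\sqrt m)}$. Pad each of these words with identity gates to length $2^{\lfloor m/2\rfloor}$, and let $W(\M,m)$ be their concatenation. Then (A) holds, and (B) holds for large $m$.

To find letter $j$, divide $j$ by $2^{\lfloor m/2\rfloor}$. If the quotient lies beyond the list, the letter is the identity. Otherwise the quotient selects a move. Compute the straight-line program of that move, and use the remainder to select a letter from it. This proves (C).

\emph{Self-reference.} For a machine $\mathsf N$, let $\mathsf N^*$ be the machine which, on input $t$, writes the description of $\mathsf N$ in front of $t$ and then runs $\mathsf N$. The description of $\mathsf N^*$ is computable from that of $\mathsf N$. Let $\mathsf A$ be a machine which, on input $(\mathsf N,t)$, uses the algorithm in (C) to output letter $\nu(t)$ of $W(\mathsf N^*,|t|+1)$.

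Put $\M=\mathsf A^*$ and $W_m=W(\M,m)$. For large $m$ and $t\in\F^m$ we have
\[
\M(t)=\mathsf A(\mathsf A,t)=W_{m+1}(\nu(t)).
\]
The machine $\M$ is now fixed, so by (C) its running time on these inputs is bounded by a polynomial in $m$. This is less than $2^{\lceil\sqrt m\rceil}$ for large $m$. Hence (A) applies for all large $m$, and it gives the required identity.
\end{proof}

\section{The Grigorchuk group as a subgroup of \texorpdfstring{$\T{U}_2$}{U2}}\label{sec:grig}

In this section $p=2$. Let $K=\{1,b,c,d\}$ be the Klein four-group, let $\gen a$ have order two, and put $F=\gen a*K$. The \emph{sections} $g|_t\in F$ of $g\in F$, and the action of $F$ on binary words, are defined as follows. On words of length one, $a$ acts as the transposition and $K$ acts trivially. We put $a|_0=a|_1=1$ and
\[
b|_0=a,\quad b|_1=c,\qquad c|_0=a,\quad c|_1=d,\qquad d|_0=1,\quad d|_1=b .
\]
These formulae define a homomorphism $F\to F\wr\Z/2\Z$, so they extend by the rules
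\[
(gh)|_t=g|_t\,h|_{tg},\qquad g|_{tt'}=(g|_t)|_{t'},\qquad (tt')g=(tg)(t'\,g|_t).
\]
Let $N$ be the kernel of the action. By definition, $\Grig=F/N$. Let $\eta:F\to K$ be the homomorphism which is the identity on $K$ and sends $a$ to $b$. The following facts are standard \cite{Grig84}, and we include the short proof.

\begin{lemma}\label{lem:contract}
If $g\in N$, then $g|_t=1$ in $F$ for all sufficiently long $t$, and $\eta(g)=1$.
\end{lemma}
\begin{proof}
A reduced word of length $r$ in $a,b,c,d$ has at most $\lceil r/2\rceil$ letters from $K$. Its sections at $0$ and $1$ therefore have length at most $\lceil r/2\rceil$. So all deep sections of $g$ have length at most one. They lie in $N$, and $a,b,c,d\notin N$, so they are trivial.

Let $\eta_0:F\to K$ be the identity on $K$ and trivial on $a$. The map $g\mapsto\eta_0(g|_0)\eta_0(g|_1)$ is a homomorphism. Checking generators, it equals $\eta_0$ followed by the automorphism $s\mapsto s|_1$ of $K$. By induction, $\eta_0(g)=1$ whenever all sections of $g$ on some level are trivial. An element of $N$ also contains an even number of letters $a$, so $\eta(g)=\eta_0(g)=1$.
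\end{proof}

We identify $K$ with the set of frames $\F^2$ by $b=(1,0)$ and $c=(0,1)$. The commuting gates
\[
\tau(b)=[f_1;\delta z],\qquad\tau(c)=[f_2;\delta z]
\]
define a homomorphism $\tau:K\to\T{U}_2$. For $w\in\T{U}_2$, define $\theta_w:F\to\T{U}_2$ by
\[
\theta_w(s)=\tau(s)\quad(s\in K),\qquad\theta_w(a)=w\,\tau(b)\,w^{-1}.
\]
Thus each free factor acts by a conjugate of a group of range one.

\begin{proposition}\label{prop:step}
There is a scheme with the following property. Let $m\ge2$, and let $W$ be a word of length at most $2^{m-1}$ with value $w$. Put $w^*=\Lambda(E_m(W))$, for any layout of clock length $m$. Then $g\in F$ lies in $\ker\theta_{w^*}$ if and only if
\[
\eta(g)=1,\qquad\text{and}\qquad tg=t\ \text{ and }\ g|_t\in\ker\theta_w\ \text{ for all }t\in\F^m .
\]
\end{proposition}
\begin{proof}
\emph{The Schreier graph.} We recall that the Schreier graph of $F$ on $\F^m$ is a line \cite{BartholdiGrigorchuk}. For $t\in\F^m$, let $n_i\in\{0,1\}$ be the parity of the number of zeros in $t_i\cdots t_m$, and put
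\[
\pos(t)=\sum_{i=1}^m n_i2^{i-1},\qquad\nu(t)=\lfloor\pos(t)/2\rfloor .
\]
Then $\pos(1^m)=0$ and $\pos(1^{m-1}0)=2^m-1$. The generator $a$ changes only $n_1$. So it exchanges the positions $2i$ and $2i+1$, and its sections are trivial.

Let $s\in K$. Then $s$ fixes $1^m$, with section in $K$, and it fixes $1^{m-1}0$, with section in $\gen a$. Every other $t$ begins with $1^j0$ for some $j\le m-2$, and then $s|_t=1$. If $s|_{1^j0}=1$, then $s$ fixes $t$. Otherwise $s$ flips $t_{j+2}$, and hence flips $n_1,\ldots,n_{j+2}$. Since $n_1=\cdots=n_{j+1}\ne n_{j+2}$, this exchanges two positions of the form $2i-1$ and $2i$.

\emph{Spreading $W$ along the line.} Let $u_t$ be the product of the first $\lceil\pos(t)/2\rceil$ terms of the sequence $W(0),W(1),\ldots$. Then $u_{1^m}=1$, $u_{1^{m-1}0}=w$, and $u_{ts}=u_t$ for $s\in K$. The formula
\[
(\kappa,t,\xi)\rho(g)=\big(\kappa,\ tg,\ \xi\,u_t^{-1}\,\theta_w(g|_t)\,u_{tg}\big)
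\]
defines a homomorphism $\rho:F\to\T{W}_m$. Clearly
\begin{equation}\label{eq:kerrho}
\rho(g)=1\iff tg=t\text{ and }g|_t\in\ker\theta_w\text{ for all }t\in\F^m .
\end{equation}

We compute what the generators do to $\xi$. Each gate is its own inverse, so $\rho(a)$ applies $u_t^{-1}u_{ta}=W(\nu(t))$. Let $s\in K$. At $t=1^m$, the map $\rho(s)$ applies $\tau(s|_t)$, which is a product of at most two gates. At $t=1^{m-1}0$ it applies $w^{-1}\theta_w(s|_t)w$, which is $\tau(b)$ if $s|_t=a$ and is trivial otherwise. At all other $t$ it fixes $\xi$.

Fix a frame $\kappa$. It follows that the map which acts as $\rho(a)$ on this frame, and trivially on the others, is an instruction of type (III) followed by the instruction of type (I) with empty $v$. The corresponding map for $\rho(s)$ is a product of instructions of type (I) with $v=1^j0$, and of type (II) with $v=1^m$ or $v=1^{m-1}0$. These lists of instructions do not depend on $W$, and they can be computed in time polynomial in $m$.

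\emph{Conjugating the finite subgroups.} For $s\in K$, let $\tr(s)\in\T{W}_m$ translate the frame by $s$. These translations commute with $\rho(F)$, so $\hat\rho(g)=\tr(\eta(g))\rho(g)$ is a homomorphism. Under $\hat\rho$, both $K$ and $\gen a$ act freely on the frames.

Let $U_K$ act as $\rho(\kappa)$ on each frame $\kappa\in K$. Let $U_a$ act as $\rho(a)$ on the frames $b$ and $d$, and trivially on the frames $1$ and $c$. By Lemma~\ref{lem:conj},
\[
U_K\,\hat\rho(s)\,U_K^{-1}=\tr(s)\quad(s\in K),\qquad U_a\,\hat\rho(a)\,U_a^{-1}=\tr(b).
\]
Put $E=U_KU_a^{-1}=U_KU_a$. By the previous step, $E$ is the product of a list of instructions which is independent of $W$ and computable in polynomial time. These lists and $\nu$ form our scheme, and $E=E_m(W)$. Note that
\[
U_K\,\hat\rho(a)\,U_K^{-1}=E\,\tr(b)\,E^{-1}.
\]

The map $\tau(s)$ adds $s$ to $(f_1,f_2)$ after every position where $z$ is $1$, while $\Lambda(\tr(s))$ does so only after the heads. Write $\tau(s)=\Lambda(\tr(s))\zeta(s)$, where $\zeta(s)$ adds $s$ at the remaining places. Elements of $\Lambda(\T{W}_m)$ fix $z$, and they neither read nor change $f_1,f_2$ at those places. So $\zeta(K)$ commutes with $\Lambda(\T{W}_m)$. Consequently
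\[
\theta_{w^*}(g)=\Lambda\big(U_K\,\hat\rho(g)\,U_K^{-1}\big)\,\zeta(\eta(g))
\]
for all $g\in F$, since both sides are homomorphisms and they agree on $K$ and on $a$.

If $\eta(g)\ne1$, this map changes the frame of every block and so is non-trivial. If $\eta(g)=1$, then by Proposition~\ref{prop:wreath} it is trivial exactly when $\rho(g)=1$. The result now follows from \eqref{eq:kerrho}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grig}]
Apply Theorem~\ref{thm:self} to the scheme of Proposition~\ref{prop:step}, and put $N_m=\ker\theta_{w_m}$ for $m\ge m_0$. Since $|W_{m+1}|\le2^{m-1}$, we have
\begin{equation}\label{eq:rec}
g\in N_m\iff\eta(g)=1,\text{ and }tg=t\text{ and }g|_t\in N_{m+1}\text{ for all }t\in\F^m .
\end{equation}
Iterating \eqref{eq:rec}, an element of $N_m$ fixes all words of length $m+(m+1)+\cdots+(m+j)$, for every $j$. Hence $N_m\le N$.

Conversely, let $g\in N$. By Lemma~\ref{lem:contract} there is a least $r$ such that all sections of $g$ on level $r$ are trivial in $F$. We show by induction on $r$ that $g\in N_m$ for every $m\ge m_0$. If $r=0$, then $g=1$. Suppose that $r>0$, and let $t\in\F^m$. The section $g|_t$ lies in $N$, and its sections on level $\max(r-m,0)<r$ are trivial. So $g|_t\in N_{m+1}$ by induction. Moreover $tg=t$, and $\eta(g)=1$ by Lemma~\ref{lem:contract}. By \eqref{eq:rec}, $g\in N_m$.

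Thus $N_{m_0}=N$, and $\theta_{w_{m_0}}$ induces an embedding of $\Grig$ in $\T{U}_2$. The theorem follows from Lemmas~\ref{lem:Up} and~\ref{lem:An}.
\end{proof}

\section{The group \texorpdfstring{$\Z_{(p)}$}{Z(p)} as a subgroup of \texorpdfstring{$\T{U}_p$}{Up}}\label{sec:roots}

In this section $p$ is an arbitrary prime, and we spread a word around a cycle instead of along a line.

We read a clock $t$ as the integer $\sum_i t_ip^{i-1}$, and we take this integer as its address. For a word $W$ over $\Sigma$, define $S_m(W)\in\T{W}_m$ by
\[
(\kappa,t,\xi)\,S_m(W)=(\kappa,\ t+1\bmod p^m,\ \xi\,W(t)).
\]
This is a product of instructions. For each frame, use the instruction of type (III), followed by the instructions of type (I) in which $v$ consists of $j$ letters $p-1$, for $j=m-1,\ldots,0$ in that order.

Put $q_m=m$ if $p\nmid m$, and $q_m=1$ otherwise. Repeating the above list $q_m$ times gives a scheme with $E_m(W)=S_m(W)^{q_m}$. Apply Theorem~\ref{thm:self} to this scheme, and for $m\ge m_0$ put
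\[
e_m=\Lambda_m(S_m(W_{m+1})),\qquad\text{so that}\qquad w_m=e_m^{\,q_m}.
\]
Let $Z_m$ be the centraliser of $e_m$ in $\T{U}_p$.

\begin{lemma}\label{lem:cent}
For $m\ge m_0$ there is an injective homomorphism $Z_{m+1}\to Z_m$ which sends $e_{m+1}^{\,q_{m+1}}$ to $e_m^{\,p^m}$.
\end{lemma}
\begin{proof}
Write $S=S_m(W_{m+1})$. For $0\le t\le p^m$, put $u_t=W_{m+1}(0)\cdots W_{m+1}(t-1)$. Then $u_0=1$, and $u_{p^m}=w_{m+1}$ because $|W_{m+1}|\le p^m$. For $g\in Z_{m+1}$, define $\hat g\in\T{W}_m$ by
\[
(\kappa,t,\xi)\hat g=(\kappa,\ t,\ \xi\,u_t^{-1}gu_t)\qquad(0\le t<p^m).
\]
The map $g\mapsto\hat g$ is an injective homomorphism.

Since $g$ commutes with $w_{m+1}$, the element $u_t^{-1}gu_t$ is the same for $t=p^m$ as for $t=0$. It follows that, at every clock value $t$, both $\hat gS$ and $S\hat g$ apply $u_t^{-1}gu_{t+1}$ to $\xi$. So $\hat g$ commutes with $S$. Finally, $S^{p^m}$ fixes the label and applies $u_t^{-1}w_{m+1}u_t$ to $\xi$, so $S^{p^m}=\hat w_{m+1}$. The required homomorphism is $g\mapsto\Lambda_m(\hat g)$.
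\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:roots}]
Use Lemma~\ref{lem:cent} to regard each $Z_{m+1}$ as a subgroup of $Z_m$. Since $e_m$ is central in $Z_m$, the elements $e_m$ become commuting elements of $Z_{m_0}\le\T{U}_p$, with
\begin{equation}\label{eq:roots}
e_{m+1}^{\,q_{m+1}}=e_m^{\,p^m}.
\end{equation}

Suppose that $e_m$ has finite order. This order is divisible by $p^m$, since $e_m$ was defined to advance the clock. By \eqref{eq:roots}, and since $p\nmid q_{m+1}$, the element $e_{m+1}$ has finite order with strictly smaller $p$-adic valuation. This cannot continue for ever, so $e_{m_0}$ has infinite order.

We now construct elements $g_m$ of the abelian group $\gen{e_{m_0},e_{m_0+1},\ldots}$ such that $g_{m+1}^{\,q_{m+1}}=g_m$ and $e_m=g_m^{\,p^j}$ for some $j$ depending on $m$. Put $g_{m_0}=e_{m_0}$. Given $g_m$, write $q=q_{m+1}$. By \eqref{eq:roots}, $e_{m+1}^{\,q}=g_m^P$ for some power $P$ of $p$. Choose integers with $\alpha q+\beta P=1$, and put $g_{m+1}=g_m^\alpha e_{m+1}^\beta$. Then $g_{m+1}^{\,q}=g_m$ and $g_{m+1}^P=e_{m+1}$, as required.

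The groups $\gen{g_m}$ form an ascending chain of infinite cyclic groups with indices $q_{m+1}$. These indices are prime to $p$, and every integer prime to $p$ divides one of them. The union of the chain is therefore isomorphic to $\Z_{(p)}$. The theorem follows from Lemmas~\ref{lem:Up} and~\ref{lem:An}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sft}]
Kim and Roush \cite{KimRoush} prove that the automorphism group of every full shift embeds in $\Aut(Y,\sigma)$. So $\Aut(Y,\sigma)$ contains $\Grig$ and every $\Z_{(p)}$.

Let $A$ be a non-trivial proper subgroup of $\Q$. After rescaling, we may assume that $1\in A$. For some prime $p$ the $p$-adic valuation is bounded below on $A$, since otherwise $A$ would contain the reciprocal of every prime power. Then $p^jA\le\Z_{(p)}$ for some $j$, and so $A$ embeds. The group $\Q$ itself does not embed, because $\Aut(Y,\sigma)$ is residually finite \cite{BLR}.
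\end{proof}

\section{Open Problems}\label{sec:open}

\begin{enumerate}[label={\bf Q\arabic*.}]
\item Does every contracting self-similar group embed in the automorphism group of a full shift?
\end{enumerate}

The proof of Proposition~\ref{prop:step} uses the fact that the non-trivial sections of the generators of $\Grig$ sit at the two ends of a long line. For Schreier graphs of higher dimension one would have to spread the relations over the graph, and not only the generators.

\begin{enumerate}[label={\bf Q\arabic*.},start=2]
\item Can the method be extended to the Heisenberg group, or to the Baumslag--Solitar groups $BS(1,q)$?
\end{enumerate}

The embedding problem for these groups is discussed in \cite{CFKP}. Theorem~\ref{thm:roots} shows that the subgroup $\Z[1/q]$ of $BS(1,q)$ is not an obstruction. However, our construction gives no automorphism which conjugates $e_{m_0}$ to its $q$th power.

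\begin{enumerate}[label={\bf Q\arabic*.},start=3]
\item Does $\Z[1/2]$ embed in $\T{H}_3$?
\end{enumerate}

By Theorem~\ref{thm:roots}, the group $\T{H}_3$ contains $\Z[1/q]$ for every odd $q$, and $\T{H}_n$ contains $\Z[1/2]$ for every $n\ge4$.

\begin{enumerate}[label={\bf Q\arabic*.},start=4]
\item Is there an infinite torsion subgroup of $\T{H}_3$ generated by finitely many transducers that are small enough to write down?
\end{enumerate}

In $\T{U}_2$ the images of $b$, $c$ and $d$ have range one. The image of $a$ comes from Theorem~\ref{thm:self}, and we have made no attempt to bound its range.

\end{document}
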